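# The twisted geometric Satake equivalence over rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the twisted Satake category of a reductive group over general coefficient rings, including rings in which the order of the twist is not invertible. As a symmetric monoidal category it is the Müger centre of the category of modules over Lusztig's quantum group. We also give a necessary and sufficient condition for it to be the representation category of the metaplectic dual group.

## 1. Introduction

### 1.1. Setting

Let $G\supset B\supset T$ be a connected reductive group over an algebraically closed field $k$. Write $\Lambda$ for the coweight lattice, $W$ for the Weyl group, $\alpha_i$ for the simple coroots and $\check\alpha_i$ for the simple roots. Put $\mathcal O=k[[t]]$.

Let $\mathcal L_0$ be one of Lysenko's line bundles on the affine Grassmannian $\mathrm{Gr}$ [Ly, §2.3], or any line bundle as in §2.1 below. It has an even $W$-invariant symmetric form $\kappa$ on $\Lambda$, possibly degenerate. Put $d_i=\kappa(\alpha_i,\alpha_i)/2$, so that $\kappa(\alpha_i,\nu)=d_i\langle\check\alpha_i,\nu\rangle$.

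The commutative coefficient ring $R$ is of one of the following kinds.

* *Étale case:* $R$ is finite over $\mathbb Z_\ell$, or over an algebraic extension of $\mathbb F_\ell$ or $\mathbb Q_\ell$, where $\ell$ is invertible in $k$.
* *Betti case:* $k=\mathbb C$, and $R$ is finite over a Noetherian ring of finite global dimension.

Fix $N$ invertible in $k$, a generator of $\mu_N(k)$, and $v\in R$ with $v^N=1$. **We do not assume that $N$ is invertible in $R$.** Put $q=v^2$ and $v_i=v^{d_i}$.

Let $\mathrm{Sat}(R)$ be the category of $G(\mathcal O)$-equivariant perverse sheaves on the punctured total space of $\mathcal L_0$ with $\mathbb G_m$-monodromy $q$. Its product $*$ is ${}^pH^0$ of convolution. Its symmetry comes from fusion, with the usual parity modification. For $R=\overline{\mathbb Q}_\ell$ this includes all the categories of [Ly].

For a root of unity $z$ in a field, put
$$\Lambda_z=\{\nu\in\Lambda: z^{2\kappa(\nu,\mu)}=1\text{ for all }\mu\},\qquad \delta_i(z)=\text{the order of }z^{2d_i}.$$
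The metaplectic dual group $H_z$ is the split reductive group over $\mathbb Z$ with weight lattice $\Lambda_z$, simple roots $\delta_i\alpha_i$ and simple coroots $\check\alpha_i/\delta_i$.

### 1.2. Previous results

For $q=1$, Mirković and Vilonen [MV] proved the Satake equivalence over Noetherian rings of finite global dimension.

Over algebraically closed coefficient fields of characteristic zero, $\mathrm{Sat}$ is $\mathrm{Rep}(H_v)$, up to a sign in the symmetry. This is due to Finkelberg–Lysenko [FL], Reich [Re] and Lysenko [Ly]. Gaitsgory–Lysenko [GL] formulated, and Zhao [Zh] proved, a canonical version over curves that accounts for the sign.

Dhillon, Li, Yun and Zhu [DLYZ] proved a t-exact monoidal equivalence between the twisted derived Satake category and the untwisted one for the group dual to $H_v$. Their methods allow modular and $\ell$-adic integral coefficients; their main structure theorem excludes characteristic two. Sandvik [Sa] proved related endoscopic equivalences for parity sheaves.

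These results describe the twisted category by a single reductive group. Corollary 2(c) shows that no such description exists when the dual root datum changes modulo $\ell$.

### 1.3. Results

Let $\dot U_R$ be Lusztig's idempotented divided-power quantum group over $R$, with weight lattice $\Lambda$, simple roots $\alpha_i$ and parameters $v_i$. Its unital modules that are finitely generated over $R$ form a braided category. The *Müger centre* $\mathcal Z(R)$ is the full subcategory of objects whose double braiding with every object is the identity.

**Theorem 1.** *For all $G,\mathcal L_0,R,v$ as above, the weight functors give an $R$-linear equivalence of symmetric monoidal categories*
$$\mathrm{Sat}(R)\simeq\mathcal Z(R).$$
*A module lies in $\mathcal Z(R)$ if and only if it satisfies, for all $\nu,\mu,i$,*
$$(q^{\kappa(\nu,\mu)}-1)1_\nu=0,\qquad (v_i^2-1)E_i=(v_i^2-1)F_i=0.\tag{1}$$

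Write $z^{\kappa(\nu,\nu)}=(-1)^{p(\nu)}$ for $\nu\in\Lambda_z$. Let $\mathrm{Rep}^\pm_R(H_z)$ be the category of representations of $H_z$ on finitely generated $R$-modules, with the symmetry multiplied by $(-1)^{p(\nu)p(\mu)}$ on weights $\nu,\mu$.

**Corollary 2.** *Let $z\in\mathbb C$ be a primitive $N$-th root of unity. Suppose that $R$ is a $\mathbb Z[z]$-algebra and $v$ is the image of $z$.*

*(a) There is an exact, fully faithful, symmetric monoidal functor $\mathrm{Rep}^\pm_R(H_z)\to\mathrm{Sat}(R)$ preserving weight spaces.*

*(b) It is an equivalence if and only if $\Lambda_{\bar v}=\Lambda_z$ and $\delta_i(\bar v)=\delta_i(z)$ for all $i$, for the reduction $\bar v$ of $v$ modulo every maximal ideal. This holds if the order of $z^2$ is invertible in $R$.*

*(c) If $R$ is a discrete valuation ring of characteristic zero and this condition fails, then $\mathrm{Sat}(R)$ is not $R$-linearly equivalent to the representation category of any flat affine group scheme over $R$.*

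Taking $N$ to be the order of $v$, part (b) gives a symmetric monoidal equivalence $\mathrm{Sat}(R)\simeq\mathrm{Rep}^\pm_R(H_v)$ over every coefficient field, including those of characteristic two.

For an example of (c), take $G=SL_2$, the determinant bundle of the standard representation, $R=\mathbb Z_2[\sqrt{-1}]$ and $v=\sqrt{-1}$. The dual group is $SL_2$ over the fraction field and $PGL_2$ over the residue field. The standard object on $\overline{\mathrm{Gr}}^{\alpha}$ has weight spaces $R,\ R/2,\ R$.

**What is new.** The main new case of Theorem 1 is that in which the root datum varies over $\operatorname{Spec}R$, or $q$ is deformed nilpotently. When the root datum is constant, the monoidal part of Corollary 2 overlaps with [DLYZ]. Over algebraically closed fields of characteristic zero, the link between the Müger centre and the quantum Frobenius is known [Ne]. We do not treat derived categories or monodromy of infinite order.

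**Method.** We construct the divided powers $E_i^{(n)}$ geometrically, verify the quantum group relations in characteristic zero, and descend to the universal coefficient ring. The action of top cohomology of intersections of semi-infinite orbits goes back, in the untwisted case, to Schieder and [FKM]. The projective generators follow [MV, §9]. The reduction to rank one in §7 is in the spirit of [BG].

## 2. Geometric preliminaries

Schemes are given their reduced structure, and Tate twists are trivialised. Put $h(\nu)=\langle2\check\rho,\nu\rangle$ and $R_\nu=R/(q^{\kappa(\nu,\mu)}-1:\mu\in\Lambda)$.

### 2.1. The twist

Let $X=\mathbb A^1$. We assume that $\mathcal L_0$ is defined on the Beilinson–Drinfeld Grassmannians $\mathrm{Gr}_{X^m}$ and has the following properties.

* It is equivariant for the arc groups, factorisable, and multiplicative for convolution, compatibly with diagonals and permutations, as in [Ly, §2.6]. On $\mathrm{Gr}_X=\mathrm{Gr}\times X$ it is pulled back from $\mathrm{Gr}$.
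* The torus $T$ acts on its fibre at $t^\nu$ by $\pm\kappa(\nu,-)$. Along the section $\prod_a(t-x_a)^{\nu_a}$, the factorisation isomorphism has order $\pm\kappa(\nu_a,\nu_b)$ on $x_a=x_b$.

The two overall signs depend on conventions and play no role. These properties hold for the bundles of [Ly] and for determinant bundles of representations $G\to SL(V)$. They pass to Levi subgroups.

Put $\mathcal L=\mathcal L_0^{\otimes2}$. Monodromy $q$ along $\mathcal L_0$ is the same as monodromy $v$ along $\mathcal L$. We regard such sheaves as twisted sheaves on $\mathrm{Gr}$ and use their derived category.

A trivialisation of $\mathcal L$ identifies twisted sheaves with ordinary ones. It suffices to have the trivialisation after a finite universal homeomorphism. Multiplying it by a function $\phi$ tensors the sheaf by $\phi^*\mathcal K$, where $\mathcal K$ is the Kummer sheaf with monodromy $v$.

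**(K)** If $v^{2m}=1$ on a module $V$, the pullback of $V\otimes\mathcal K$ under $y\mapsto y^{2m}$ is constant. Parallel transport from $y=1$ to $y=-1$ is multiplication by $v^m$.

To see this, put $N'=\gcd(N,2m)$ and use the section $w=y^{2m/N'}$ of the torsor $w^{N'}=y^{2m}$.

Choose nonzero vectors $\sigma_\nu\in\mathcal L_{t^\nu}$. Along $\prod_a(t-x_a)^{\nu_a}$, the section
$$\sigma_{\nu_1,\dots,\nu_m}=\prod_{a<b}(x_a-x_b)^{\pm2\kappa(\nu_a,\nu_b)}\ \sigma_{\nu_1}\boxtimes\dots\boxtimes\sigma_{\nu_m}\tag{2}$$
extends to a trivialisation over $X^m$. On the diagonal, $\sigma_{\nu_1,\nu_2}/\sigma_{\nu_1+\nu_2}$ is a $k^\times$-valued 2-cocycle. It is symmetric because the exponents are even, so it is a coboundary because $\Lambda$ is free. We rescale the $\sigma_\nu$ to make it $1$. We remain free to rescale them by a character of $\Lambda$.

### 2.2. Weight functors

Let $M$ be a standard Levi subgroup and $Y^0$ a component of $\mathrm{Gr}_M$. Let $Y^\pm$ be its attractor and repeller for a dominant cocharacter $\gamma$ with centraliser $M$. They have maps $p_\pm:Y^\pm\to\mathrm{Gr}$ and $r_\pm:Y^\pm\to Y^0$, and $Y^+\cap Y^-=Y^0$. There is a unique $\gamma$-equivariant isomorphism $p_\pm^*\mathcal L\cong r_\pm^*\mathcal L$ extending the identity on $Y^0$.

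Braden's theorem [Br, DG, Ri] says that, for $K\in\mathrm{Sat}(R)$ and any complex $L$, applying $r_{+!}p_+^*$ gives a bijection
$$\operatorname{Hom}(p_{-!}r_-^*L,K)\xrightarrow{\sim}\operatorname{Hom}(L,r_{+!}p_+^*K).\tag{3}$$
It applies to twisted sheaves because the underlying isomorphism of functors is local on $Y^0$. In a local semi-invariant trivialisation, $K$ is an ordinary complex equivariant for $\gamma^N$. The same holds for equivariant complexes over $X^m$, where these functors commute with base change and preserve universal local acyclicity [FS, §IV.6].

For $M=T$ the attractors and repellers are the semi-infinite orbits $S_\nu$ and $T_\nu$, and $\sigma_\nu$ trivialises $\mathcal L$ on both. Their intersections with the orbit $\mathrm{Gr}^\lambda$ are empty or of pure dimensions $h(\lambda+\nu)/2$ and $h(\lambda-\nu)/2$ respectively [MV, Theorem 3.2].

Hence $R\Gamma_c(S_\nu,K)$ lies in degrees $\le h(\nu)$, and cohomology with supports in $T_\nu$ lies in degrees $\ge h(\nu)$. By (3), both are concentrated in degree $h(\nu)$. We obtain exact functors
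$$\omega_\nu(K)=H_c^{h(\nu)}(S_\nu,K)=\operatorname{Hom}(R_{T_\nu},K[h(\nu)]),\tag{4}$$
where $R_{T_\nu}$ is extended by zero. If $\mathrm{Gr}^\lambda$ is open in the support of $K$, then $\omega_\lambda(K)$ is its stalk there. So $\omega=\bigoplus\omega_\nu$ is faithful.

Let $\mathrm{CT}_M$ be $r_{+!}p_+^*$, shifted by $h(\nu)-h_M(\nu)$ on the component of $t^\nu$. Base change gives $\omega=\omega^M\circ\mathrm{CT}_M$. Since $\omega^M$ is t-exact and faithful, $\mathrm{CT}_M$ takes values in $\mathrm{Sat}_M(R)$.

### 2.3. Standard and costandard objects

The stabiliser of $t^\lambda$ in $G(\mathcal O)$ is connected and acts on $\mathcal L_{t^\lambda}$ through $\pm2\kappa(\lambda,-)$. So equivariant twisted local systems on $\mathrm{Gr}^\lambda$ correspond to finitely generated $R_\lambda$-modules $V$. They are constant in the trivialisation given by the equivariant $d$-th root of $\mathcal L|_{\mathrm{Gr}^\lambda}$, where $d=\gcd(N,2\kappa(\lambda,\Lambda))$. The case $G=T$ shows that each $\omega_\nu(K)$ is an $R_\nu$-module.

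Let $\Delta_\lambda(V)$ and $\nabla_\lambda(V)$ be the perverse $!$- and $*$-extensions. By the dimension estimates, their weight spaces are the top compactly supported cohomology of $S_\nu\cap\mathrm{Gr}^\lambda$ and the top Borel–Moore homology of $T_\nu\cap\mathrm{Gr}^\lambda$. The coefficients have fibre $V$ and monodromy by powers of $v$. Therefore
$$\begin{aligned}
\omega_\nu\Delta_\lambda(V)&=\bigoplus_{Z\in\operatorname{Irr}(S_\nu\cap\mathrm{Gr}^\lambda)}V/(v^{e(Z)}-1)V,\\
\omega_\nu\nabla_\lambda(V)&=\bigoplus_{Z\in\operatorname{Irr}(T_\nu\cap\mathrm{Gr}^\lambda)}\ker(v^{e(Z)}-1\mid V).
\end{aligned}\tag{5}$$
These formulas are natural in $V$, and $v^{e(Z)}$ generates the monodromy on the smooth locus of $Z$.

The same computation applies to open subsets. If $O\subset S_\nu$ is open, the image of $H_c^{h(\nu)}(O,\Delta_\lambda(V))$ is the sum of the terms with $Z\cap O\neq\emptyset$. If an element of $\omega_\nu\nabla_\lambda(V)$ restricts to zero on an open $O\subset T_\nu$, its components with $Z\cap O\ne\emptyset$ vanish.

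### 2.4. Fusion

**Lemma 3.** *There are natural isomorphisms*
$$J:\omega(K_1)\otimes_R\omega(K_2)\xrightarrow{\sim}\omega(K_1*K_2)$$
*making $\omega$ monoidal. The symmetry becomes $v^{\kappa(\nu_1,\nu_2)}$ times the flip on weights $\nu_1,\nu_2$. The functors $\mathrm{CT}_M$ commute with $*$, compatibly with $J$.*

*Proof.* Form the fusion product over $X^m$ as in [MV, §§4–6], starting from ${}^pH^0(K_1\boxtimes^L\dots\boxtimes^LK_m)$. It is the proper pushforward of a complex that is locally constant in the $X^m$-direction. So it is universally locally acyclic, and it is fibrewise perverse by semismallness. Up to shift, a complex with these two properties is the intermediate extension from the locus of distinct points.

Hyperbolic restriction preserves both properties. Over distinct points it commutes with the external product, by the Künneth formula and t-exactness for $G^m$. Hence it commutes with fusion, transitively in $M$. The parity modification removes the Koszul signs. This reduces the lemma to $G=T$.

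Take modules $V_a$ placed at $t^{\nu_a}$. In the trivialisation (2), their fusion product over distinct points is
$$\bigotimes_aV_a\otimes\bigotimes_{a<b}\bigl((x_a-x_b)^{\pm2\kappa(\nu_a,\nu_b)}\bigr)^*\mathcal K .$$
By (K), each Kummer factor is constant on this module. Trivialise it at $x_a-x_b=1$. These trivialisations are multiplicative in the exponent, hence compatible with merging adjacent points. This gives an associative $J$, namely parallel transport from $(1,0)$ to $(0,0)$. Exchanging two points replaces the trivialisation at $1$ by that at $-1$, so (K) gives the symmetry. ∎

### 2.5. The input from characteristic zero

Let $(\mathbb O,\mathbb E)$ be $(\mathbb Z_\ell,\overline{\mathbb Q}_\ell)$ in the étale case and $(\mathbb Z,\mathbb C)$ in the Betti case. We use the following part of [Ly, Theorem 2.1 and §3]; see also [Zh].

**(S)** For $R=\mathbb E$ and $v=z$, the category $\mathrm{Sat}$ is semisimple. Its simple objects are $\mathrm{IC}_\lambda=\Delta_\lambda(\mathbb E)=\nabla_\lambda(\mathbb E)$ for dominant $\lambda\in\Lambda_z$. The graded space $\omega(\mathrm{IC}_\lambda)$ has the character of the irreducible $H_{z,\mathbb E}$-module $V_z(\lambda)$.

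This holds for every bundle of §2.1. Indeed, a multiple of $\kappa$ is one of Lysenko's forms [Ly, §2.2.1]. An equivariant line bundle on a normalised Schubert variety is determined by its characters at the fixed points. So a power of $\mathcal L_0$ agrees there with one of his bundles, and one takes a root of the Kummer sheaf. The Betti case follows by comparison.

## 3. Quantum groups

On each component of the Dynkin diagram, the $d_i$ are a common integer multiple of the minimal symmetrising integers. So $\dot U_R$ is a specialisation of Lusztig's integral form, taken with one indeterminate per component. Write $\binom na_i$ for the balanced Gaussian binomial at $v_i$. All modules below have finitely many weights.

We recall four facts from [Lu, Chapters 3, 5, 23, 31, 32, 37, 41] and [Ja, §8.30].

**(Q1)** For $i\ne j$, the operators $E_i^{(a)}$ and $F_j^{(b)}$ commute, and
$$E_i^{(a)}F_i^{(b)}1_\nu=\sum_c\binom{a-b+\langle\check\alpha_i,\nu\rangle}{c}_iF_i^{(b-c)}E_i^{(a-c)}1_\nu .$$
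Thus $\dot U1_\nu=U^+U^-1_\nu=U^-U^+1_\nu$. An anti-automorphism $\tau$ fixes each $1_\nu$ and exchanges $E_i^{(a)}$ with $F_i^{(a)}$.

**(Q2)** Lusztig's invertible braid operators act on every module, so its set of weights is $W$-stable. A vector of weight $\lambda$ killed by all $E_i^{(n)}$, $n>0$, generates a quotient of the Weyl module of highest weight $\lambda$.

**(Q3)** For $x,y$ of weights $\nu_1,\nu_2$, put $m_j=\langle\check\alpha_i,\nu_j\rangle$. Then
$$\begin{aligned}
E_i^{(n)}(x\otimes y)&=\sum_{a+b=n}v_i^{\,b(m_1+a)}E_i^{(a)}x\otimes E_i^{(b)}y,\\
F_i^{(n)}(x\otimes y)&=\sum_{a+b=n}v_i^{\,a(b-m_2)}F_i^{(a)}x\otimes F_i^{(b)}y .
\end{aligned}$$

**(Q4)** The braiding is $\Theta\circ v^{-\kappa}\circ\mathrm{flip}$, where
$$\Theta=\prod_{\beta>0}\sum_{n\geq0}(-1)^nv_\beta^{-n(n-1)/2}(v_\beta-v_\beta^{-1})^n[n]_\beta!\;F_\beta^{(n)}\otimes E_\beta^{(n)} .$$
The product is taken in a suitable order. Each pair $E_\beta,F_\beta$ is conjugate under braid operators to some $E_i,F_i$, and $v_\beta=v_i$.

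**Lemma 4.** *A graded $R$-linear map $f:V\to V'$ of $\dot U_R$-modules that commutes with all $E_i^{(n)}$ is $\dot U_R$-linear.*

*Proof.* Make $\operatorname{Hom}_R(V,V')$ a module using the antipode. The vector $f$ has weight $0$ and is killed by all $E_i^{(n)}$, $n>0$. By (Q2) it is invariant. ∎

**Lemma 5.** *A module $V$, finitely generated over $R$, lies in $\mathcal Z(R)$ if and only if (1) holds. The braiding on $\mathcal Z(R)$ is $v^\kappa\circ\mathrm{flip}$.*

*Proof.* If (1) holds, then $(v_\beta^2-1)E_\beta$ and $(v_\beta^2-1)F_\beta$ vanish on $V$. So $\Theta=1$ on $V\otimes V'$ and on $V'\otimes V$ for every $V'$. Also $v^{2\kappa}=1$ there. This proves sufficiency and the formula for the braiding.

Conversely, let $x$ be the lowest weight vector of a Weyl module of regular highest weight $\lambda$, and let $y\in V_\nu$. The double braiding sends $y\otimes x$ to
$$q^{-\kappa(\nu,w_0\lambda)}\Bigl(y\otimes x-\sum_i(v_i-v_i^{-1})F_iy\otimes E_ix+\cdots\Bigr).$$
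The omitted terms have other weights in the second factor. The vectors $x$ and $E_ix$ are bases of their weight spaces, and regular dominant weights generate $\Lambda$. This gives the relations for $1_\nu$ and $F_i$. A highest weight vector in the first factor gives those for $E_i$ in the same way. ∎

Since $(v_i-v_i^{-1})E_iE_i^{(n-1)}=(v_i^n-v_i^{-n})E_i^{(n)}$, the relations (1) imply
$$(v_i^{2n}-1)E_i^{(n)}=(v_i^{2n}-1)F_i^{(n)}=0.\tag{6}$$

Fix a reduced word $(i_1,\dots,i_L)$ for $w_0$. An element $b$ of the crystal $\mathcal B(\lambda)$ has string coordinates $(a_1,\dots,a_L)$, with $b=\tilde f_{i_1}^{a_1}\cdots\tilde f_{i_L}^{a_L}b_\lambda$. Put $F_b=F_{i_1}^{(a_1)}\cdots F_{i_L}^{(a_L)}$. Call $b$ *$z$-divisible* if $\delta_{i_j}(z)$ divides $a_j$ for all $j$. We need two more published facts.

**(Q5)** The $F_b$, applied to the highest weight vector, give a basis of the integral Weyl module. It is unitriangular with respect to the canonical basis [Li, §10].

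**(Q6)** For dominant $\lambda\in\Lambda_z$, the crystal of $V_z(\lambda)$ embeds in $\mathcal B(\lambda)$, preserving the highest element and intertwining $\tilde f_i$ with $\tilde f_i^{\delta_i}$ [Ka, §5].

Every $z$-divisible element lies in the image of this embedding. So there are at most $\dim V_z(\lambda)$ of them.

Let $\pi$ be a finite set of dominant coweights, closed under going down in the dominance order. Let $\mathbf S_\pi(R)$ be the quotient of $\dot U_R$ by (1) and by the $1_\nu$ with $\nu\notin W\pi$. Put
$$A=\mathbb O[v]/(v^N-1),\qquad r_\pi=\sum_{z\in\mu_N(\mathbb E)}\ \sum_{\lambda\in\pi\cap\Lambda_z}(\dim V_z(\lambda))^2 .$$
Each of our rings $R$ is an $A$-algebra, and $\mathbf S_\pi(R)=R\otimes_A\mathbf S_\pi(A)$.

**Lemma 6.** *The elements $F_b1_\lambda\tau(F_{b'})$, with $\lambda\in\pi$ and $b,b'\in\mathcal B(\lambda)$, span $\mathbf S_\pi(R)$ over $R$. The $\mathbb O$-module $\mathbf S_\pi(A)$ is generated by at most $r_\pi$ elements.*

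*Proof.* Let $\lambda\in\pi$ be maximal and write $\mathbf S=\mathbf S_\pi(R)$. By (Q2), $\mathbf S/\mathbf S1_\lambda\mathbf S=\mathbf S_{\pi\setminus\{\lambda\}}(R)$, and $\mathbf S1_\lambda$ is a quotient of the Weyl module. The first claim follows from (Q5), the anti-automorphism $\tau$, and induction.

By (1) and (6), the element $F_b1_\lambda\tau(F_{b'})$ is killed by $v^d-1$, where
$$d=d(\lambda,b,b')=\gcd\bigl(N,\ 2\kappa(\lambda,\Lambda),\ 2d_{i_j}a_j,\ 2d_{i_j}a'_j\ \ (1\le j\le L)\bigr).$$
Its $A$-span is therefore generated by $d$ elements over $\mathbb O$. Now $d$ is the number of $z\in\mu_N(\mathbb E)$ such that $\lambda\in\Lambda_z$ and both $b,b'$ are $z$-divisible. Hence $\sum d(\lambda,b,b')\le r_\pi$. ∎

## 4. Geometric raising operators

Let $M_i$ be the Levi subgroup of semisimple rank one attached to $i$. We define operators on $\omega^{M_i}$; they then act on $\omega=\omega^{M_i}\circ\mathrm{CT}_{M_i}$. So in this section we work in $\mathrm{Gr}_{M_i}$ and write $\alpha=\alpha_i$.

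Let $u:\mathbb G_a\to M_i$ parametrise the negative root subgroup. The Iwasawa decomposition for $SL_2$ gives
$$Z_{\nu,n}:=S_{\nu+n\alpha}\cap T_\nu=\{t^\nu u(ct^{-n}):c\in(k[t]/t^n)^\times\}.$$
This is a point for $n=0$, and $\mathbb G_m\times\mathbb A^{n-1}$ for $n>0$.

The ratio $\phi$ of the two trivialisations of $\mathcal L$ on $Z_{\nu,n}$ is an invertible function of $T$-weight $\pm2\kappa(n\alpha,-)=\pm2nd_i\check\alpha$. Hence
$$\phi(c)=g_i(\nu,n)\,c(0)^{\pm2nd_i},\qquad g_i(\nu,n)\in k^\times,\quad g_i(\nu,0)=1 .$$

To normalise the constants, use the line $C=\{(x,0)\}\subset X^2$. Given $\nu_1,\nu_2$ and $a,b\ge0$, put $f_x=(t-x)^at^b$ and
$$\mathcal Y=\{(t-x)^{\nu_1}t^{\nu_2}u(c/f_x):\ x\in C,\ c\in(k[t]/f_x)^\times\}.\tag{7}$$
This family is smooth over $C$. Its fibre at $0$ is $Z_{\nu_1+\nu_2,a+b}$, and its other fibres are $Z_{\nu_1,a}\times Z_{\nu_2,b}$.

Put $m_j=\langle\check\alpha,\nu_j\rangle$. At $x=1$, the section $c=1$ passes through
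$$(c_1,c_2)=\bigl(t^{-m_2-b},\ (t-1)^{-m_1-a}\bigr).\tag{8}$$
In the local coordinates $t-1$ and $t$, these have constant terms $1$ and $(-1)^{m_1+a}$.

The sections $\sigma_{\nu_1,\nu_2}$ and $\sigma_{\nu_1+a\alpha,\nu_2+b\alpha}$ extend $\phi$ to an invertible function on $\mathcal Y$. It is constant along the section $c=1$, which is an affine line. Comparing $x=0$ with $x=1$ gives
$$g_i(\nu_1+\nu_2,a+b)=g_i(\nu_1,a)\,g_i(\nu_2,b).$$
Thus $g_i(\nu,n)=g_i(0,1)^n$. The $\alpha_i$ are linearly independent and $k^\times$ is divisible. So we may rescale the $\sigma_\nu$ by a character to make $g_i=1$ for every $i$.

A point $c$ with $\phi(c)=1$ has a cycle class $[c]\in H_c^{2n}(Z_{\nu,n},\phi^*\mathcal K)$. This group is $R/(v_i^{2n}-1)$, with generator $[1]$. By (K),
$$[c]=[1]\ \text{ if }c(0)=1,\qquad [c]=v_i^n[1]\ \text{ if }c(0)=-1.\tag{9}$$

**Definition.** View $\xi\in\omega_\nu(K)$ as a morphism $R_{T_\nu}\to K[h(\nu)]$. Applying $H_c^{2n}(S_{\nu+n\alpha},-)$ gives a map
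$$H_c^{2n}(Z_{\nu,n},\phi^*\mathcal K)\to\omega_{\nu+n\alpha}(K).$$
Let $E_i^{(n)}\xi$ be the image of $[1]$.

These operators are natural in $K$ and commute with extension of scalars. They satisfy $(v_i^{2n}-1)E_i^{(n)}=0$. By the description of (3), $E_i^{(0)}$ is the identity.

**Proposition 7.** *Under $J$, the operators $E_i^{(n)}$ satisfy the coproduct formula (Q3).*

*Proof.* By Lemma 3 we may work in $M_i$. Let $\mathcal N$ be the fusion product of $K_1,K_2$ over $C$. Its weight sheaves $\omega_\nu(\mathcal N)$ are constant on $C$, and $J$ is transport from $1$ to $0$. Here the fixed component of total weight $\nu$ is a union of copies of $C$ meeting over $0$. The sections (2) agree at that point, so they trivialise the twist on the union.

Take $\xi_j\in\omega_{\nu_j}(K_j)$ and put $\nu=\nu_1+\nu_2$. Extend $\xi_1\otimes\xi_2$ to a section of $\omega_\nu(\mathcal N)$. By (3) it corresponds to a morphism
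$$\xi:R_{\mathcal T}\to\mathcal N[h(\nu)].$$
Here $\mathcal T$ is the union of the repelling families of those finitely many pairs $(\nu_1',\nu_2')$ with sum $\nu$ that meet the support. The fibre of $\xi$ at $0$ is $J(\xi_1\otimes\xi_2)$. Its fibre at $1$ is induced by $\xi_1\boxtimes\xi_2$, and is zero on the pieces belonging to other pairs.

Restrict $\xi$ to the attractor of total weight $\nu+n\alpha$, and take the compactly supported direct image to $C$ in degree $2n$. This gives a map of sheaves $\mathcal H\to\omega_{\nu+n\alpha}(\mathcal N)$.

The attractor meets $\mathcal T$ in a finite union of closed families (7), indexed by $(\nu'_1,\nu'_2,a,b)$ with $a+b=n$. They have the same fibre at $0$ and are disjoint elsewhere. Let $\mathcal H_{\mathcal Y}$ be the corresponding direct image from one family. A check on stalks identifies $\mathcal H$ with the subsheaf of $\bigoplus\mathcal H_{\mathcal Y}$ of tuples whose stalks at $0$ agree.

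The cycle classes of the sections $c=1$ therefore define a global section of $\mathcal H$. Its image in $\omega_{\nu+n\alpha}(\mathcal N)$ has value $E_i^{(n)}J(\xi_1\otimes\xi_2)$ at $0$. By (8), (9) and the Künneth formula, its value at $1$ is
$$\sum_{a+b=n}v_i^{\,b(m_1+a)}E_i^{(a)}\xi_1\otimes E_i^{(b)}\xi_2 .$$
No Koszul signs occur, because cycle classes have even degree. ∎

## 5. Descent to the universal ring

Consider the following three properties of $G$.

* **(Gen)** For $\mu\ne w_0\lambda$, the space $\omega_\mu\Delta_\lambda(V)$ is the sum of the images of the $E_i^{(n)}$, $n>0$.
* **(Cogen)** For $\nu\ne\lambda$, no nonzero vector of $\omega_\nu\nabla_\lambda(V)$ is killed by all $E_i^{(n)}$, $n>0$.
* **(Rel)** For $R=\mathbb E$ and every $v\in\mu_N(\mathbb E)$, the $E_i^{(n)}$ extend to a natural $\dot U_{\mathbb E}$-action on $\omega$ satisfying (1).

**Proposition 8.** *These three properties imply Theorem 1 for $G$ and all $R$.*

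*Proof.* Let $\mathrm{Sat}_\pi(R)$ consist of the objects supported on $Y=\bigcup_{\lambda\in\pi}\mathrm{Gr}^\lambda$. Let $\mathbf D_\pi(R)$ be the endomorphism algebra of $\omega$ on this subcategory. It contains the projectors $1_\nu$ and the $E_i^{(n)}$.

*Step 1: representability and base change.* Let $\Gamma=G(\mathcal O/t^m)$, with $m$ large enough that $\Gamma$ acts on $(Y,\mathcal L)$. Write $\mathrm{act},\mathrm{pr}:\Gamma\times Y\to Y$ for the action and the projection. Put
$$C_\nu=\mathrm{act}_!\,\mathrm{pr}^*R_{T_\nu\cap Y}[2\dim\Gamma-h(\nu)].$$
For $K\in\mathrm{Sat}_\pi(R)$, adjunction and equivariance give $R\!\operatorname{Hom}(C_\nu,K)=R\Gamma(\Gamma,\omega_\nu K)$. This lies in degrees $\geq0$, and its $H^0$ is $\omega_\nu K$.

The perverse cohomology sheaves of $C_\nu$ are equivariant. Taking $K$ to be the top one shows that $C_\nu\in{}^pD^{\le0}$. Hence $P_\nu={}^pH^0C_\nu$ represents $\omega_\nu$, with universal element given by the class of $1\in\Gamma$.

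Thus $P=\bigoplus P_\nu$ is a projective generator. It follows that $\omega$ identifies $\mathrm{Sat}_\pi(R)$ with the finitely generated modules over $\mathbf D_\pi(R)=\omega(P)$.

The complex $C_\nu$, its universal element and $R\Gamma_c(S_\mu,-)$ all commute with $R\otimes_A^L-$. Taking top cohomology gives
$$\mathbf D_\pi(R)=R\otimes_A\mathbf D_\pi(A),\tag{10}$$
compatibly with the $1_\nu$ and $E_i^{(n)}$. Write $\mathbf D=\mathbf D_\pi(A)$. By (10) and (S), the algebra $\mathbf D\otimes_{\mathbb O}\mathbb E$ is semisimple of dimension $r_\pi$.

*Step 2: $\mathbf D$ is free over $\mathbb O$.* Let $\lambda\in\pi$ be maximal. The functor $\omega_\lambda$ is restriction to the open orbit $\mathrm{Gr}^\lambda$, and its adjoints are $\Delta_\lambda$ and $\nabla_\lambda$. Hence $1_\lambda\mathbf D1_\lambda=A_\lambda$ and $\mathbf D/\mathbf D1_\lambda\mathbf D=\mathbf D_{\pi\setminus\{\lambda\}}(A)$. Moreover
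$$\omega\Delta_\lambda(V)=\mathbf D1_\lambda\otimes_{A_\lambda}V,\qquad \omega\nabla_\lambda(V)=\operatorname{Hom}_{A_\lambda}(1_\lambda\mathbf D,V).\tag{11}$$

By (5) and Yoneda's lemma, both $\mathbf D1_\lambda$ and $1_\lambda\mathbf D$ are direct sums of $A$-modules $A/(v^e-1)$ with $e\mid N$. The same is then true of $\mathbf D1_\lambda\otimes_{A_\lambda}1_\lambda\mathbf D$, which is therefore $\mathbb O$-free.

The multiplication map from this tensor product to $\mathbf D$ is injective after tensoring with $\mathbb E$, by semisimplicity. So it is injective. By induction, $\mathbf D$ has a filtration by left ideals whose layers are $\mathbb O$-free and of the form $\omega\Delta_\lambda(V)$. In particular, $\mathbf D$ is $\mathbb O$-free of rank $r_\pi$.

*Step 3: the lowering operators are integral.* Let $L$ be a $\mathbf D$-module, free of finite rank over $\mathbb O$. By (Rel), $L_{\mathbb E}=L\otimes_{\mathbb O}\mathbb E$ is a $\dot U_A$-module. Call $L$ *good* if it is stable under $\dot U_A$.

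Each layer from Step 2 is good. By (Gen) it is generated under $U^+$ by its lowest weight space, which all $F_i^{(n)}$, $n>0$, kill. Now apply (Q1).

Suppose $0\to L'\to L\to L''\to0$ is exact, with $L'$ and $L''$ good. The inclusion $L''\to L_{\mathbb E}/L'$ is a graded $U^+$-linear map between $\dot U_A$-modules. By Lemma 4 its image is a submodule, so $L$ is good.

It follows that $\mathbf D$ is good, and hence $F_i^{(n)}\in\mathbf D$. We obtain a homomorphism $\mathbf S_\pi(A)\to\mathbf D$. Let $\mathbf I$ be its image.

*Step 4: surjectivity.* Let $\lambda\in\pi$ be maximal. The $\dot U_A$-module $\mathbf D1_\lambda/\mathbf I1_\lambda$ has no weight $\lambda$, hence no weight $w_0\lambda$. By (11) and (Gen), it is zero.

Put $V=1_\lambda\mathbf D/1_\lambda\mathbf I$. This is a right $\mathbf I$-module with $V1_\lambda=0$. So $\operatorname{Hom}_{A_\lambda}(V,V)$ is an $\mathbf I$-submodule of $\omega\nabla_\lambda(V)$ with no weight $\lambda$. By (Cogen) it is zero, so $V=0$.

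Thus $\mathbf D1_\lambda\mathbf D\subset\mathbf I$. Induction on $\pi$ gives $\mathbf I=\mathbf D$.

*Step 5: conclusion.* By Lemma 6, $\mathbf S_\pi(A)$ is generated by at most $r_\pi$ elements over $\mathbb O$. It surjects onto a free module of rank $r_\pi$, so the surjection is an isomorphism. By (10), $\mathbf S_\pi(R)\cong\mathbf D_\pi(R)$ for all $R$, compatibly with enlarging $\pi$.

By Lemma 5, $\omega$ is therefore an equivalence $\mathrm{Sat}(R)\to\mathcal Z(R)$. Proposition 7 and Lemma 4 show that $J$ is $\dot U_R$-linear. Lemmas 3 and 5 show that the symmetries agree. ∎

Step 5 also shows that the $\mathbb O$-generators in Lemma 6 are a basis. Consequently
$$\mathbf S_\pi(R)=\bigoplus_{\lambda,b,b'}\ R/(v^{d(\lambda,b,b')}-1)\cdot F_b1_\lambda\tau(F_{b'}).\tag{12}$$

## 6. Semisimple rank one

Suppose $G$ has one simple coroot $\alpha=\alpha_i$, with reflection $s$. Let $\lambda$ be dominant and put $m=\langle\check\alpha,\lambda\rangle$. Both $S_\lambda\cap\mathrm{Gr}^\lambda$ and $T_{s\lambda}\cap\mathrm{Gr}^\lambda$ are open cells $\mathbb A^m$ in $\mathrm{Gr}^\lambda$. For $0\le n\le m$, the variety $Z_{s\lambda,n}$ is open and dense in $S_{s\lambda+n\alpha}\cap\mathrm{Gr}^\lambda$. Likewise $Z_{\lambda-n\alpha,n}$ is open and dense in $T_{\lambda-n\alpha}\cap\mathrm{Gr}^\lambda$.

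*Proof of (Gen).* An element $\xi\in\omega_{s\lambda}\Delta_\lambda(V)=V$ is a section of the local system on the open cell. Then $E^{(n)}\xi$ is the class of the point $1\in Z_{s\lambda,n}$ with coefficient $\xi$. Such classes exhaust the top compactly supported cohomology. Hence
$$\omega_{s\lambda+n\alpha}\Delta_\lambda(V)=E^{(n)}\omega_{s\lambda}\Delta_\lambda(V).\tag{13}$$

*Proof of (Cogen).* By purity, $\xi\in\omega_{\lambda-n\alpha}\nabla_\lambda(V)$ is a section of a local system with fibre $V$ on the smooth connected variety $Z_{\lambda-n\alpha,n}$. The map defining $E^{(n)}\xi$ is the associated Gysin map to $H_c^{2m}(\mathbb A^m,V)=V$. So $E^{(n)}\xi$ is the value of $\xi$ at the point $1$. It vanishes only if $\xi=0$.

*Proof of (Rel).* Let $R=\mathbb E$, $\delta=\delta_i(v)$ and $\lambda\in\Lambda_v$, so that $\delta\mid m$. We have $E^{(n)}=0$ unless $\delta\mid n$. We also use [Lu, 34.1.2]:
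$$\binom na_i=0\qquad\text{if }\delta\mid n\text{ and }\delta\nmid a.\tag{14}$$

Let $x$ be a lowest weight vector of $\omega(\mathrm{IC}_\lambda)$. By (13) and (S), the vectors $E^{(n)}x$ with $\delta\mid n$ and $0\le n\le m$ form a basis. We claim that
$$D=E^{(a)}E^{(b)}-\binom{a+b}{a}_iE^{(a+b)}$$
kills $x$. Argue by induction on $a+b$. By weights and (14), we may assume that $a,b$ are positive multiples of $\delta$ and $a+b\le m$.

Expand $D(x\otimes x)$ using Proposition 7. In the terms where both factors are raised, the induction hypothesis lets us multiply divided powers as in $U^+$. These terms cancel, because the coproduct of the quantum group is multiplicative. Thus
$$D(x\otimes x)=Dx\otimes x+v_i^{-(a+b)m}\,x\otimes Dx.$$

On the other hand, $x\otimes x$ is the lowest weight vector of a simple summand of $\mathrm{IC}_\lambda*\mathrm{IC}_\lambda$. By (13), $D(x\otimes x)=c\,E^{(a+b)}(x\otimes x)$ for a scalar $c$. Comparing coefficients of the nonzero vector $E^{(a)}x\otimes E^{(b)}x$ gives $c=0$. Hence $Dx=0$.

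The Weyl module has a basis $w_0,\dots,w_m$ with
$$E^{(a)}w_n=\binom{n+a}{a}_iw_{n+a},\qquad F^{(a)}w_n=\binom{m-n+a}{a}_iw_{n-a}.$$
By (14), the $w_n$ with $\delta\nmid n$ span a submodule. The quotient satisfies (1). By the claim, it is isomorphic to $\omega(\mathrm{IC}_\lambda)$ compatibly with all $E^{(n)}$. Transport the $\dot U_{\mathbb E}$-action, and extend it to all objects by semisimplicity.

By Proposition 8, Theorem 1 holds in semisimple rank one.

## 7. The general case

Apply §6 to $\mathrm{CT}_{M_i}K$. It gives natural operators $F_i^{(n)}$ on $\omega(K)$. They satisfy the rank-one relations and, by Lemma 3, the formulas (Q3). Submodules of $\omega(K)$ for the $i$-th rank-one quantum group correspond to subobjects of $\mathrm{CT}_{M_i}K$.

Let $S^i_\mu$ be the fibre of the projection $S_\mu\to S_\mu^{M_i}$ over $t^\mu$. Define $T^i_\nu\subset T_\nu$ in the same way.

**Lemma 9** (compare [BG]). *If $\mu\ne w_0\lambda$, no irreducible component of $S_\mu\cap\mathrm{Gr}^\lambda$ lies in every $S^i_\mu$. If $\nu\neq\lambda$, no irreducible component of $T_\nu\cap\mathrm{Gr}^\lambda$ lies in every $T^i_\nu$.*

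*Proof.* For any $K$, let $I_i(K)\subset\omega_\mu(K)$ be the image of
$$H_c^{h(\mu)}(S_\mu\setminus S^i_\mu,K)=H_c^{h_{M_i}(\mu)}(S^{M_i}_\mu\setminus\{t^\mu\},\mathrm{CT}_{M_i}K).$$
By §2.3, $I_i(\Delta_\lambda(V))$ is the sum of the terms of (5) with $Z\not\subset S^i_\mu$.

The lemma does not involve the twist, so take $R=\mathbb E$, $v=1$ and $K=\mathrm{IC}_\lambda$. In the ordinary Satake equivalence, $\mathrm{CT}_{M_i}$ is restriction to the dual Levi subgroup.

Consider a simple summand of $\mathrm{CT}_{M_i}K$ in which $\mu$ is a weight, but not the lowest one. The corresponding cycle has positive dimension, so the $\mu$-weight space of this summand lies in $I_i(K)$. Thus $I_i(K)$ contains the image of the $i$-th Chevalley raising operator.

These images span $\omega_\mu(K)$ when $\mu\neq w_0\lambda$. This proves the first claim. Translation by $w_0$ gives the second. ∎

*Proof of (Gen).* Let $K=\Delta_\lambda(V)$ and fix $i$. By (Q1), the spaces $\omega_{\mu-n\alpha_i}(K)$, $n>0$, generate under the $E_i^{(a)}$ a rank-one submodule of $\bigoplus_{n\in\mathbb Z}\omega_{\mu+n\alpha_i}(K)$.

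The quotient has no weights below $\mu$. So the support of the corresponding sheaf on $\mathrm{Gr}_{M_i}$ meets $S_\mu^{M_i}$ at most in $t^\mu$. Hence $I_i(K)$ maps to zero in the quotient, that is,
$$I_i(K)\subset\sum_{n>0}E_i^{(n)}\omega_{\mu-n\alpha_i}(K).$$
By Lemma 9, the $I_i(K)$ span $\omega_\mu(K)$ when $\mu\ne w_0\lambda$.

*Proof of (Cogen).* Let $K=\nabla_\lambda(V)$, and let $\xi\in\omega_\nu(K)$ be killed by all $E_i^{(n)}$, $n>0$. For each $i$, it generates a rank-one submodule with no weights above $\nu$. The support of the corresponding subobject of $\mathrm{CT}_{M_i}K$ meets $T^{M_i}_\nu$ at most in $t^\nu$.

So $\xi$ restricts to zero on $T_\nu^{M_i}\setminus\{t^\nu\}$. By (3), it restricts to zero on $T_\nu\setminus T^i_\nu$. If $\nu\ne\lambda$, then Lemma 9 and §2.3 give $\xi=0$.

*Proof of (Rel).* Let $R=\mathbb E$. Write $L_\lambda=\omega(\mathrm{IC}_\lambda)$, with lowest and highest weight vectors $x_\lambda$ and $y_\lambda$. Call a graded subspace *stable* if all $E_i^{(n)}$ and $F_i^{(n)}$ preserve it. The weights of a stable subspace are $W$-invariant, by the rank-one case.

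A nonzero stable subspace of $L_\lambda$ contains $y_\lambda$ by (Cogen), and hence contains $x_\lambda$. By (Gen), it is all of $L_\lambda$.

Next, $x_\lambda\otimes y_\mu$ generates $L_\lambda\otimes L_\mu$. By (Q3) and (Gen), the stable subspace $L$ it generates contains $L_\lambda\otimes y_\mu$. By (Q3) and induction on $n$, the subspace $\{y:L_\lambda\otimes y\subset L\}$ is preserved by each $E_i^{(n)}$ and $F_i^{(n)}$. So it equals $L_\mu$.

It follows that, for $\nu=w_0\lambda+\mu$, evaluation at $x_\lambda\otimes y_\mu$ is an injection
$$\operatorname{Hom}(\mathrm{IC}_\lambda*\mathrm{IC}_\mu,K)\to\omega_\nu(K).\tag{15}$$
By (S) and Lemma 3, the left side has the same dimension as the corresponding Hom space for $H_v$. Fix $K$ and $\nu\in\Lambda_v$, and take $\lambda,\mu$ sufficiently dominant. The Brauer–Klimyk formula shows that this dimension is $\dim\omega_\nu(K)$. So (15) is bijective.

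For $i\ne j$ and $c>0$, weight considerations give $F_j^{(c)}E_i^{(a)}x_\lambda=0$ and $E_i^{(c)}F_j^{(b)}y_\mu=0$. By (Q3),
$$E_i^{(a)}F_j^{(b)}(x_\lambda\otimes y_\mu)=E_i^{(a)}x_\lambda\otimes F_j^{(b)}y_\mu=F_j^{(b)}E_i^{(a)}(x_\lambda\otimes y_\mu).$$
By (15) and naturality, these operators commute on every $\omega(K)$. Thus the commutation relations in (Q1) hold.

Let $L'$ be the simple $\dot U_{\mathbb E}$-module of highest weight $\lambda$, with lowest weight vector $x'$. Consider the subspace of $L_\lambda\oplus L'$ generated from $(x_\lambda,x')$ by the raising operators. It is stable, by the commutation relations, and it surjects onto both summands. Its lowest weight space is one-dimensional, so it contains neither summand. Both summands are simple, so it is the graph of an isomorphism $L_\lambda\cong L'$.

Hence our operators define a $\dot U_{\mathbb E}$-action on every $\omega(K)$. The relations (1) hold by the rank-one case.

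Proposition 8 and Lemma 5 now prove **Theorem 1**. ∎

## 8. Proof of Corollary 2

Write $\delta_i=\delta_i(z)$ and $\beta_i=\delta_i\alpha_i$. Let $\mathcal Z^\circ(R)\subset\mathcal Z(R)$ consist of the modules with weights in $\Lambda_z$ on which $E_i^{(n)}=F_i^{(n)}=0$ whenever $\delta_i\nmid n$. It is closed under subquotients and tensor products.

**(a)** We identify $\mathcal Z^\circ(R)$ with $\mathrm{Rep}^\pm_R(H_z)$. This is a form of Lusztig's quantum Frobenius, with signs removed as in [Lu, Chapter 33] and [Ne]. The following argument works for all orders of $z$.

Let $\mathbf S^\circ_\pi$ be the quotient of $\mathbf S_\pi(\mathbb Z[z])$ by the conditions defining $\mathcal Z^\circ$. The spanning argument of Lemma 6 is valid over any ring. With (Q6), it shows that $\mathbf S_\pi^\circ$ is spanned by at most $\sum_{\lambda\in\pi\cap\Lambda_z}(\dim V_z(\lambda))^2$ elements.

Embed $\mathbb Z[z]$ in $\mathbb E$. By (1), (6) and Theorem 1,
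$$\mathbf S^\circ_\pi\otimes_{\mathbb Z[z]}\mathbb E=\prod_{\lambda\in\pi\cap\Lambda_z}\operatorname{End}(L_\lambda),$$
which has exactly that dimension. So $\mathbf S_\pi^\circ$ is free and embeds in this product.

The form $z^{\kappa(\nu,\mu)}(-1)^{p(\nu)p(\mu)}$ on $\Lambda_z$ is alternating with values in $\{\pm1\}$. Write it as $\epsilon(\nu,\mu)\epsilon(\mu,\nu)$, with $\epsilon$ bilinear and $\{\pm1\}$-valued. Put $\eta_i=z^{d_i\delta_i^2}=\pm1$, and define
$$e_i1_\nu=\epsilon(\beta_i,\nu)E_i^{(\delta_i)}1_\nu,\qquad f_i1_\nu=\eta_i\,\epsilon(\nu+\beta_i,\beta_i)F_i^{(\delta_i)}1_\nu .$$

For $m=\langle\check\alpha_i,\nu\rangle/\delta_i$ we have $z^{\kappa(\beta_i,\nu)}=\eta_i^m$. In particular, $p(\beta_i)=0$. Also $\binom{a\delta_i}{b\delta_i}_i=\eta_i^{b(a-b)}\binom ab$ by [Lu, 34.1.2]. Substituting into (Q1) and the product rule for divided powers gives
$$[e_i,f_j]=0\ \ (i\neq j),\qquad [e_i,f_i]1_\nu=m1_\nu,$$
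$$\frac{e_i^a}{a!}1_\nu=\pm E_i^{(a\delta_i)}1_\nu,\qquad \frac{f_i^a}{a!}1_\nu=\pm F_i^{(a\delta_i)}1_\nu .$$
On finite-dimensional modules the Serre relations follow by $\mathfrak{sl}_2$-theory. So $L_\lambda$ becomes $V_z(\lambda)$.

Thus $\mathbf S^\circ_\pi$ is the $\mathbb Z[z]$-algebra generated in $\prod\operatorname{End}V_z(\lambda)$ by the weight projectors and the classical divided powers. This is the generalised Schur algebra of $H_z$ for $\pi\cap\Lambda_z$. After base change to $R$, its modules are the representations of $H_{z,R}$ with weights in $W\pi$ [Don, Dot]. This gives the equivalence of abelian categories.

By (Q3), the action of $e_i$ on a tensor product is conjugate to $e_i\otimes1+1\otimes e_i$ by the operator $\epsilon(\nu_1,\nu_2)$. The same holds for $f_i$. Since $\epsilon$ is bilinear, it defines a monoidal structure on the equivalence. It turns the symmetry $z^\kappa\circ\mathrm{flip}$ into $(-1)^{p(\nu_1)p(\nu_2)}\,\mathrm{flip}$.

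**(b)** Suppose the condition holds. Then $R_\nu=0$ for $\nu\notin\Lambda_z$, and $v_i^{2n}-1$ is a unit for $\delta_i\nmid n$. By (1) and (6), $\mathcal Z^\circ(R)=\mathcal Z(R)$.

Suppose it fails at a maximal ideal $\mathfrak m$. If $\Lambda_{\bar v}\neq\Lambda_z$, choose a dominant $\lambda\in\Lambda_{\bar v}\setminus\Lambda_z$. By (12), $1_\lambda\ne0$ in $\mathbf S_\pi(R/\mathfrak m)$ for $\pi\ni\lambda$. If instead $n=\delta_i(\bar v)$ properly divides $\delta_i$, choose a regular dominant $\lambda\in N\Lambda$. By (12), $F_i^{(n)}1_\lambda\ne0$ there. In both cases the regular module lies in $\mathcal Z(R)$ but not in $\mathcal Z^\circ(R)$.

If the order of $z^2$ is invertible in $R$, then $\bar v^2$ has the same order in every residue field. So the condition holds.

**(c)** By (1) and (6), every torsion-free object of $\mathcal Z(R)$ lies in $\mathcal Z^\circ(R)$. By (b), some object is therefore not a quotient of a torsion-free object. But every finitely generated representation of a flat affine group scheme over a discrete valuation ring is such a quotient [Se, §2.2]. This property is preserved by $R$-linear equivalences. ∎
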